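# Ringdown plus tail, exactly: convergence and completeness of quasinormal modes on Schwarzschild

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, after an explicit time, a scalar or Regge–Wheeler wave on Schwarzschild with compactly supported data equals a convergent sum over all quasinormal modes plus a branch cut integral. The time is optimal. This establishes the decomposition proposed by Leaver in 1986. We also prove the "log 3" law for the overtones, and we show that the overtones span a dense subspace of all smooth solutions. For all angular momenta together, we obtain a ringdown-plus-tail expansion whose error decays at an arbitrarily large exponential rate, and a cubic bound on the total number of quasinormal frequencies.

## 1. Introduction

### 1.1 Setting

We use units with $2M=1$ and the tortoise coordinate $x=r+\log(r-1)\in\mathbb R$. We study

$$\partial_t^2\psi+H\psi=0,\qquad H=-\partial_x^2+V,\qquad V=\Big(1-\frac1r\Big)\Big(\frac{\ell(\ell+1)}{r^2}+\frac{1-s^2}{r^3}\Big),\tag{1.1}$$

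with $s\in\{0,2\}$, integer $\ell\ge s$, and data $(\psi,\partial_t\psi)|_{t=0}=(\psi_0,\psi_1)$.

The *full equation* on $\mathbb R_t\times\mathbb R_x\times S^2$ has $-\Delta_{S^2}$ in place of $\ell(\ell+1)$ and is restricted to harmonics $\ell\ge s$. For $s=0$ it is $\Box_g(\psi/r)=0$. For $s=2$ it is the Regge–Wheeler equation of linearized gravity.

For $\operatorname{Re}p>0$ let $G(p)=(H+p^2)^{-1}$. Its kernel $G(x,y;p)$ is the Laplace transform of the retarded Green function $\mathcal G(t,x,y)$. The kernel continues meromorphically to a neighbourhood of

$$\Sigma=\{p\neq0:\ |\arg p|\le\pi\}$$

on the logarithmic surface, so the two banks of the cut are distinct. Its poles in $\Sigma$ are the *quasinormal frequencies*, and they form a set $\mathcal R_\ell$. In physics notation, $\omega=ip$. The *tail density* is

$$\rho(\sigma)=\frac1{2\pi i}\big(G(\sigma e^{-i\pi})-G(\sigma e^{i\pi})\big),\qquad\sigma>0 .$$

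**Convention.** We show that for each $\ell$ at most finitely many poles lie on the banks. Residues at such poles, if there are any, get weight $\frac12$. Integrals of $\rho$ through them are finite parts, that is, means of the integrals passing above and below the pole.

### 1.2 Previous work

Costin and Huang [CH] found the leading tail for inverse power potentials from the singularity of $G$ at $p=0$. They named Price's law on Schwarzschild as the goal. That law has since been proved, with its leading coefficient [DSS, Ta, Hi, AAG]. These theorems have power-law errors, which hide every quasinormal mode.

Quasinormal frequencies were defined rigorously in [BM, SZ], and for Kerr in [GW, St1]. For large $\ell$ they are located in strips [SZ] and in a small sector [HZ] around the undamped axis. For $s=0$, Hitrik and Zworski [HZ] proved that at least $cR^3$ of them have modulus at most $R$. Stucker [St2] proved a Weyl law in a small sector, and the absence of frequencies with $|p|\le c\ell$ in that sector for large $\ell$.

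With a positive cosmological constant there is no cut. In that case asymptotic mode expansions [BH, Dy] and a global cubic upper bound [Je] are known. A convergent expansion is known for the exactly solvable Pöschl–Teller potential [Be].

Leaver [Le] proposed that at late times the Schwarzschild Green function is a mode sum plus a cut integral. Its convergence, including the threshold found below, has been studied formally and numerically [An, CO, ACW, P1, P2]. The overtone asymptotics were found numerically by Nollert [No] and derived formally by Motl [Mo] and Motl–Neitzke [MN]. To my knowledge, none of the following five theorems has been proved before.

### 1.3 Results

**Theorem 1 (exact expansion).** *Fix $\ell$.*

*(a) For $t>|x|+|y|$,*

$$\mathcal G(t,x,y)=\sum_{p_*\in\mathcal R_\ell}\operatorname*{Res}_{p=p_*}e^{pt}G(x,y;p)+\int_0^\infty e^{-\sigma t}\rho(x,y;\sigma)\,d\sigma .\tag{1.2}$$

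*The series converges absolutely, and so does the integral at $0$ and $\infty$. Convergence is locally uniform, with all derivatives. Hence for smooth data supported in $[-L,L]$ and $t>|x|+L$,*

$$\psi=\sum_{p_*\in\mathcal R_\ell}\operatorname*{Res}_{p=p_*}e^{pt}G(p)(p\psi_0+\psi_1)+\int_0^\infty e^{-\sigma t}\rho(\sigma)(\psi_1-\sigma\psi_0)\,d\sigma .\tag{1.3}$$

*(b) For $t<|x|+|y|$ the terms of the series in (1.2) are unbounded.*

*(c) For $\tau>L$, the waveform at null infinity, $\lim_{x\to\infty}\psi(\tau+x,x)$, is given by (1.3) with $t$ replaced by $\tau$ and $G$ replaced by the continuation of $\lim_{x\to\infty}e^{px}G(x,y;p)$.*

The threshold does not depend on $\ell$. So (1.3), summed over $\ell$ last, represents every solution of the full equation with smooth data supported in $[-L,L]\times S^2$.

**Theorem 2 (all overtones).** *Apart from finitely many points, $\mathcal R_\ell$ consists of simple poles $p_n,\bar p_n$, $n\ge n_0(\ell)$, with*

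$$p_n=-\frac12\Big(n+\frac12\Big)+i\,\frac{\log3}{4\pi}+O(n^{-1/2}).$$

*Put $a_n=2(-1)^{n+s/2}/\sqrt3$. There are solutions $u_n$ of $(H+p_n^2)u_n=0$ such that*

$$\operatorname*{Res}_{p=p_n}G=\frac{a_n+O(n^{-1/2})}{4\pi i\,n}\,u_n(x)u_n(y),\qquad u_n(x)=e^{-p_nx}+a_ne^{p_nx}+O\big(n^{-1/2}e^{|x\operatorname{Re}p_n|}\big).$$

Because of the tail, a wave is in general not the sum of its mode series. Quasinormal modes are therefore usually called incomplete. They are nevertheless complete in the sense of functional analysis.

**Theorem 3 (completeness).** *Fix $\ell$ and any $n_1\ge n_0(\ell)$. Every smooth solution of (1.1) on $\mathbb R^2$ is a limit, locally uniformly with all derivatives, of finite linear combinations of the modes $e^{p_nt}u_n$ and $e^{\bar p_nt}\bar u_n$ with $n\ge n_1$. Moreover, compactly supported data are determined by the coefficients of these modes in (1.3).*

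The last two theorems concern all angular momenta together.

**Theorem 4 (ringdown and tail for the full equation).** *Let $\nu>0$. Assume that $\nu\notin\frac2{\sqrt{27}}(\mathbb N_0+\frac12)$ and that no quasinormal frequency has real part $-\nu$. (This excludes countably many $\nu$.) For all $L,m$ there are $C,K$ with the following property. Every solution of the full equation with smooth data supported in $[-L,L]\times S^2$ satisfies, for $t\ge0$ and $|x|\le L$,*

$$\psi=\sum_\ell\sum_{\substack{p_*\in\mathcal R_\ell\\ \operatorname{Re}p_*>-\nu}}\operatorname*{Res}_{p=p_*}e^{pt}G_\ell(p)(p\psi_{0,\ell}+\psi_{1,\ell})+\sum_\ell\int_0^\nu e^{-\sigma t}\rho_\ell(\sigma)(\psi_{1,\ell}-\sigma\psi_{0,\ell})\,d\sigma+\psi_{\rm rem}.$$

*The inner sums are finite, both sums over $\ell$ converge in $C^\infty$, and*

$$\|\psi_{\rm rem}(t)\|_{C^m([-L,L]\times S^2)}\le Ce^{-\nu t}\|(\psi_0,\psi_1)\|_{H^K}.$$

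**Theorem 5 (global count).** *Count each $p\in\mathcal R_\ell$ with $2\ell+1$ times its order as a pole. For $R\ge1$, the number of quasinormal frequencies in $\Sigma$ with $|p|\le R$ is at most $CR^3$.*

For $s=0$ this order is sharp, by [HZ]. We do not treat Kerr or $s=1$.

**Method.** Section 3 makes the monodromy idea of [MN] rigorous along the cut, where the exponentials involved stay bounded. Phragmén–Lindelöf then gives the asymptotics in every direction. Section 4 treats low frequencies by a monotonicity formula on complex paths. Section 7 uses complex scaling at the barrier top, in the spirit of [BCD, SZ, BH].

## 2. Jost solutions

Put $\Lambda=\ell+\frac12$ and $q=e^{2\pi ip}$. We study

$$f''=(V+p^2)f.\tag{2.1}$$

We need two continuations of $V$ from the real axis.

**The left branch.** We have $r=1+\mathsf W(e^{x-1})$, where $\mathsf W$ is the principal Lambert function. So $V$ is holomorphic and $2\pi i$-periodic on the simply connected set $\{e^x\notin(-\infty,-1]\}$. For $\operatorname{Re}x<0$ we have $V=\sum_{j\ge1}\alpha_je^{jx}$, with $\sum|\alpha_j|e^{-j}\le C\Lambda^2$.

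**The right branch.** The Schwarz–Christoffel map $r\mapsto r+\log(r-1)$ sends the lower half-plane conformally onto the lower half-plane slit along $-i\pi+(-\infty,0]$. So $V$ continues to $\{\operatorname{Re}x\ge0,\ \operatorname{Im}x\le0\}\setminus\{-i\pi\}$.

For large $|x|$ we have $r=x-\log x+o(1)$. By Rouché's theorem, this branch continues to $\{|x|\ge X,\ |\arg x|\le3\pi\}$. Fix $X$ so large that on this set, for all $\ell$,

$$\big|x^2V+\tfrac14-\Lambda^2\big|\le\Lambda^2/10.\tag{2.2}$$

**The singularity.** The two branches agree for $-\pi<\operatorname{Im}x\le0$. They pass on opposite sides of $x=-i\pi$, which corresponds to $r=0$. There

$$z:=x+i\pi=r+\log(1-r)=-r^2/2+O(r^3).$$

So $r$ is a convergent power series in $z^{1/2}$, and for fixed $\ell$,

$$V=\frac{s^2-1}{4z^2}+O(|z|^{-3/2}).\tag{2.3}$$

**The outgoing solution.** Let $|\arg p|\le2\pi$, $|x|\ge X$ and $|\arg(px)|\le\pi/2$. Set $f_+=e^{-px}m$, where

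$$m(x)=1+\int_x^{\infty}\frac{1-e^{-2p(y-x)}}{2p}V(y)m(y)\,dy$$

and the integral is along the ray through $x$. The kernel is bounded by $1/|p|$. So the Neumann series converges, is holomorphic in $(x,p)$, and gives

$$|m-1|+|m'/p|\le2\big(e^{C\Lambda^2/|px|}-1\big).\tag{2.4}$$

We continue $f_+$ by (2.1), through $|x|\ge X$, to the positive axis and then to $\mathbb R$.

**The ingoing solution.** Set

$$f_-=e^{px}\sum_{n\ge0}h_ne^{nx},\qquad h_0=1,\qquad n(n+2p)h_n=\sum_{j=1}^n\alpha_jh_{n-j}.$$

Induction on the partial sums gives

$$\sum_n|h_n|e^{-n}\le\prod_{n\ge1}\Big(1+\frac{C\Lambda^2}{n|n+2p|}\Big).\tag{2.5}$$

Thus $f_-$ is defined for $\operatorname{Re}x<-1$ and continues by (2.1) throughout the left branch. It satisfies

$$f_-(x+2\pi i)=qf_-(x).\tag{2.6}$$

It is meromorphic in $p$, with at most simple poles at $p=-n/2$, $n\ge1$. Hence $\phi=(1-q^2)f_-$ is entire in $p$.

Let $W=f_-'f_+-f_-f_+'$ and $D=(1-q^2)W$. For $x\le y$,

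$$G(x,y;p)=G(y,x;p)=\frac{f_-(x)f_+(y)}{W}=\frac{\phi(x)f_+(y)}{D},$$

and $G(x,y;\bar p)=\overline{G(x,y;p)}$.

Since $0<V\in L^1(\mathbb R)$, standard one-dimensional scattering theory applies for $\operatorname{Re}p\ge0$, $p\ne0$. There $W\neq0$, and $W\ge2p$ if $p>0$. For fixed $\ell$ and $|p|\ge1$ in this half-plane, uniformly in $x\in\mathbb R$,

$$e^{\pm px}f_\pm=1+O(1/|p|),\qquad e^{\pm px}f'_\pm=\mp p+O(1).\tag{2.7}$$

**Lemma 2.1.** *For each $\delta>0$ there is $C$, independent of $\ell$, such that $|f(0)|+|f'(0)|\le e^{C|p|}$ for $f\in\{\phi,f_+\}$, $|p|\ge\delta\Lambda$ and $|\arg p|\le2\pi$.*

*Proof.* For $f_+$, use (2.4) at $x=Xe^{-i\arg p}$. Then apply Gronwall's inequality along $|x|=X$ and $[0,X]$, where $|V+p^2|\le C|p|^2$.

For $\phi$, first let $\operatorname{dist}(2p,\mathbb Z)\ge\frac14$. We have $(n|n+2p|)^{-1}\le n^{-2}+|n+2p|^{-2}$ and $\sum_n\log(1+C\Lambda^2/n^2)\le C'\Lambda$. So the product in (2.5) is at most $e^{C\Lambda}$. Apply Gronwall's inequality on $[-2,0]$. The resulting bound $e^{C(\Lambda+|p|)}$ extends to the omitted discs by the maximum principle. ∎

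## 3. Large frequencies in every direction

In this section $\ell$ is fixed. Put

$$\kappa=2i\cos(\pi s/2),\qquad\sigma=-\operatorname{Re}p,\qquad\varepsilon=|p|^{-1/2}.$$

Note that $\kappa^2=-4$.

**Proposition 3.1.** *Uniformly for $x\in\mathbb R$, $|p|\ge1$ and $\pi/2\le\arg p\le\pi$,*

$$f_+=\kappa qe^{px}+e^{-px}+O(\varepsilon e^{\sigma|x|}),\qquad\phi=(1-q^2)e^{px}+\kappa qe^{-px}+O(\varepsilon e^{\sigma|x|}),$$

$$D=2p\,\big(1+3q^2+O(\varepsilon)\big).$$

*Proof.* Define the *amplitudes* $(A,B)$ of a solution $f$ at a point $x$ by

$$f(x)=Ae^{px}+Be^{-px},\qquad f'(x)=p(Ae^{px}-Be^{-px}).$$

We will show that the amplitudes at $x=0$ are

$$(\kappa q,\,1)+O(\varepsilon)\ \text{ for }f_+,\qquad(1-q^2,\,\kappa q)+O(\varepsilon)\ \text{ for }\phi.\tag{3.1}$$

*Step 1: passing the singularity.* Let $|\operatorname{Im}p|\le1$ and let $\sigma$ be large, with $\arg p$ near $\pi$. Consider the three segments

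$$S_j=\{\arg z=(j-\tfrac12)\pi,\ \ |p|^{-1}\le|z|\le\pi\},\qquad j=0,1,2,$$

joined by the arc $|z|=|p|^{-1}$. The segment $S_1$ ends at $x=0$. Both $S_0$ and $S_2$ end at $x=-2\pi i$, in the right and left branch respectively. On this whole set, $\zeta=pz$ satisfies $|\zeta|\ge1$ and $|\operatorname{Re}\zeta|\le\pi$. On $S_j$ we have $\arg\zeta=(j+\frac12)\pi+o(1)$.

The model equation $\beta''=\big(1+\frac{s^2-1}{4\zeta^2}\big)\beta$ has the solutions

$$\beta_0(\zeta)=\sqrt{2\zeta/\pi}\,K_{s/2}(\zeta),\qquad\beta_j(\zeta)=\beta_0(e^{-ij\pi}\zeta).$$

The continuation formula and the asymptotics of $K_{s/2}$ [DLMF, §§10.34, 10.40] give

$$\beta_{j-1}=\beta_{j+1}+\kappa\beta_j,\qquad\beta_j=e^{-(-1)^j\zeta}\big(1+O(1/\zeta)\big)\quad\text{for }|\arg\zeta-j\pi|\le\pi.\tag{3.2}$$

These asymptotics may be differentiated. So a fundamental matrix of the model equation and its inverse are uniformly bounded on our set.

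Write (2.1) as a system for $(f,f'/p)$. By (2.3), it differs from the model system by $O(|p|^{-1}|z|^{-3/2})$. The integral of this error over our set is $O(\varepsilon)$.

Let $f$ have amplitudes $(A,B)$ at $0$, and put $\mu=|A|+|B|$. By variation of constants, $(f,f'/p)$ is everywhere within $O(\varepsilon\mu)$ of the corresponding vector for $Ae^{-i\pi p}\beta_1+Be^{i\pi p}\beta_2$. Use $\beta_2=\beta_0-\kappa\beta_1$ on $S_0$, and $\beta_1=\beta_3+\kappa\beta_2$ on $S_2$. Up to errors $O\big(\mu(\varepsilon+|pz|^{-1})\big)$, the amplitudes of $f$ are then

$$(A-\kappa qB,\ B)\text{ on }S_0,\qquad(A,B)\text{ on }S_1,\qquad(A,\ B+\kappa q^{-1}A)\text{ on }S_2.\tag{3.3}$$

*Step 2: $f_+$ on the cut.* Let $\arg p=\pi$. The Volterra equation for $m$ holds along the negative imaginary axis up to $x=-2\pi i$. So the amplitudes of $f_+$ at the end of $S_0$ are $(0,1)+O(1/|p|)$. Now (3.3) gives (3.1) for $f_+$.

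*Step 3: $\phi$ on the cut.* Take $f=f_-$, with $p$ as in Step 1 and $\operatorname{dist}(2p,\mathbb Z)\ge\frac14$. By (2.6), its amplitudes at the end of $S_2$ are exactly $(A,q^{-2}B)$. So (3.3) gives

$$(1-q^2)B=\kappa qA+O(\varepsilon\mu).$$

The periodic function $e^{-px}f_-$ has constant Fourier coefficient $h_0=1$. Hence its integral from $0$ to $-2\pi i$, along $S_1$, the arc and $S_2$, equals $-2\pi i$. Evaluate this integral using (3.3). The arc and the terms containing $e^{-2px}$ contribute $O(\mu/|p|)$, and the errors contribute $O(\varepsilon\mu)$. Therefore

$$A=1+O(\varepsilon\mu).$$

Since $|1-q^2|$ is bounded below, the two relations give $\mu=O(1)$, and then (3.1) for $\phi$. The maximum principle extends (3.1) to the omitted discs.

*Step 4: the quadrant.* Multiply each of the four errors in (3.1) by $p^{1/2}$. The resulting functions are holomorphic on $\{|p|\ge1,\ \pi/2\le\arg p\le\pi\}$. They are of exponential type by Lemma 2.1. They are bounded on $\arg p=\pi$ by Steps 2 and 3. They are bounded on $\arg p=\pi/2$ by (2.7), since $q=e^{-2\pi|p|}$ there.

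The opening angle is less than $\pi$, so the Phragmén–Lindelöf theorem proves (3.1) in the whole quadrant.

*Step 5: conclusion.* In the quadrant $|q|\le1$. So

$$D=2p(A_\phi B_+-B_\phi A_+)=2p\big(1-q^2-\kappa^2q^2+O(\varepsilon)\big).$$

For real $x$, write

$$f(x)=Ae^{px}+Be^{-px}+\int_0^x\frac{\sinh p(x-y)}{p}V(y)f(y)\,dy.$$

Apply Gronwall's inequality to $e^{-\sigma|x|}f$, using $V\in L^1$. This shows that the integral is $O(|p|^{-1}e^{\sigma|x|})$. ∎

**Proof of Theorem 2.** The zeros of $1+3q^2$ are simple and lie at

$$p_n^0=-\tfrac12\big(n+\tfrac12\big)+\tfrac{i\log3}{4\pi}.$$

In $\operatorname{Im}p\ge0$, outside the discs $|p-p_n^0|<\frac1{20}$, the function $|1+3q^2|$ is bounded below. By Rouché's theorem, the large zeros of $D$ in the closed quadrant consist of one simple zero $p_n=p_n^0+O(n^{-1/2})$ in each disc. Poles do not accumulate at $0$, by Proposition 4.2(i) below.

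Put $u_n=f_+(\cdot,p_n)$. At $p_n^0$ we have $q=-i(-1)^n/\sqrt3$, so $\kappa q=a_n$. This gives the formula for $u_n$.

The solution $\phi(\cdot,p_n)$ is a multiple of $u_n$. Comparing second amplitudes in (3.1), the factor is $a_n+O(n^{-1/2})$. Cauchy's estimate gives $D'(p_n)=-8\pi ip_n(1+O(n^{-1/2}))$. The residue formula follows. ∎

Combining Proposition 3.1, (2.7) and conjugation symmetry, we also obtain

$$|G(x,y;p)|\le\frac C{|p|}e^{\sigma_+(|x|+|y|)},\qquad\Big|\frac{f_-(y,p)}{W(p)}\Big|\le\frac C{|p|}e^{|\sigma||y|},\tag{3.4}$$

where $\sigma_+=\max(\sigma,0)$. These bounds hold for all large $p\in\Sigma$ outside the discs and their conjugates. In particular they hold on the banks, since $\frac{\log3}{4\pi}>\frac1{20}$.

## 4. Low frequencies

**Lemma 4.1.** *Let $g\not\equiv0$ solve $g_{ww}=Qg$ along a polygonal path in the $w$-plane with unit tangent $\mathbf e$. Suppose $|\arg\mathbf e|\le\pi/4$, $Q\ne0$ and $|\arg Q|<\pi/4$. Then $\mathcal N=\operatorname{Re}(\bar gg_w)$ is strictly increasing along the path.*

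*Proof.* Its derivative in arclength is $\operatorname{Re}(\bar{\mathbf e})|g_w|^2+\operatorname{Re}(\mathbf eQ)|g|^2>0$. ∎

**Proposition 4.2.** *Let $b>0$.*

*(i) For fixed $\ell$, as $p\to0$ in $\Sigma$, we have $G=O(1)$ on $[-b,b]^2$ and $1/W=O(|p|^{-1/2})$.*

*(ii) There are $\delta,\ell_0,C>0$ such that for $\ell\ge\ell_0$, $G$ has no poles in $\Sigma\cap\{|p|\le\delta\ell\}$. On that set, $\|G(p)\|_{L^2(-b,b)\to L^2(-b,b)}\le C\ell^{-2}$.*

*Proof.* We may enlarge $b$, so assume $b\ge X$.

*The condition at infinity.* Put $w=\log x$ and $g=x^{-1/2}f_+$. Then $g_{ww}=Qg$ with

$$Q=x^2V+\tfrac14+p^2x^2.$$

Assume $be^\pi|p|\le\Lambda/4$. Follow the segment from $\log b$ to $\log b+\pi-i\arg p$, and then the horizontal half-line to the right. On the segment, $|px|^2\le\Lambda^2/16$. On the half-line, $px>0$. By (2.2), Lemma 4.1 applies.

On the half-line, (2.4) gives $\mathcal N=-|p|e^{-2px}\big(1+O_\ell(1/(px))\big)$ for large $px$. Hence $\mathcal N<0$ at $x=b$, that is,

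$$\operatorname{Re}(\bar f_+f_+')(b)-\frac{|f_+(b)|^2}{2b}<0.\tag{4.1}$$

For fixed $\ell$ and small $p$, compare with the point where $px$ equals a large constant. This shows that the left side of (4.1) is at most $-c|p|$. So

$$|f_+(b)|+|f_+'(b)|\ge c|p|^{1/2}.\tag{4.2}$$

*Proof of (i).* Since $V>0$, the function $f_-(\cdot,0)$ is positive, strictly increasing and convex. Therefore $\liminf_{x\to\infty}xf_-'/f_-\ge1$. Enlarge $b$ so that $\operatorname{Re}(f_-'/f_-)(b)>\frac3{4b}$ for $p$ near $0$.

By (4.1), $\operatorname{Re}(f_+'/f_+)(b)<\frac1{2b}$. Since $(f_-'/f_-)(b)$ is bounded, it follows that

$$|W|=|f_-f_+|\,\Big|\frac{f_-'}{f_-}-\frac{f_+'}{f_+}\Big|\ge c\big(|f_+|+|f_+'|\big)\quad\text{at }x=b.$$

Thus $f_+/W$ is bounded on $[-b,b]$, and so is $G$. The bound on $1/W$ follows from (4.2).

*The condition at the horizon.* Let $2p\notin\mathbb Z$. Put $w=e^{x/2}$, $w_0=e^{-b/2}$ and $g=w^{1/2}f_-$. Then $g_{ww}=Qg$ with

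$$Q=\frac{4V+4p^2-\frac14}{w^2}=\frac4e\,\ell(\ell+1)\big(1+O(|w|^2)\big)+O(1)+\frac{4p^2-\frac14}{w^2}.$$

Choose $b$ large, then $\delta$ small and $\ell_0$ large. For $\ell\ge\ell_0$ and $|p|\le\delta\ell$, Lemma 4.1 applies on the path $-w_0\to iw_0\to w_0$.

By (2.6), $g(e^{i\pi}w)=iq\,g(w)$. Hence $\mathcal N(-w_0)=-|q|^2\mathcal N(w_0)$. Since $\mathcal N$ increases strictly, this forces $\mathcal N(w_0)>0$, that is,

$$\operatorname{Re}(\bar f_-f_-')(-b)>-\tfrac14|f_-(-b)|^2.\tag{4.3}$$

*Proof of (ii).* Shrink $\delta$ so that (4.1) holds and $\operatorname{Re}(V+p^2)\ge c\ell^2$ on $[-b,b]$. Suppose $(H+p^2)u=F$ on $[-b,b]$, and that the Cauchy data of $u$ at $\pm b$ are multiples of those of $f_\pm$. Integration by parts, (4.1) and (4.3) give

$$\|u'\|^2+c\ell^2\|u\|^2\le\|F\|\|u\|+|u(b)|^2+|u(-b)|^2.$$

For large $\ell$ the trace inequality absorbs the boundary terms, so $\|u\|\le C\ell^{-2}\|F\|$. Taking $F=0$ shows that $W\ne0$. Taking $u=G(p)F$ gives the bound. The bound is uniform, so it also excludes poles with $2p\in\mathbb Z$. ∎

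## 5. Proofs of Theorems 1 and 5

**Proof of Theorem 1.** (a) The function $\mathcal G(\cdot,x,y)$ is exponentially bounded, and it is smooth for $t>|x-y|$. So for $t>|x|+|y|$ and a large fixed $a$,

$$\mathcal G=\lim_{N\to\infty}\frac1{2\pi i}\int_{a-iN}^{a+iN}e^{pt}G\,dp,\qquad N\in\mathbb N.$$

Apply the residue theorem in the rectangle $[-N,a]+i[-N,N]$, slit along the negative axis. Its left, top and bottom sides avoid the discs of Section 3. By (3.4), the top and bottom sides contribute $O(1/N)$. The left side contributes $O(e^{-N(t-|x|-|y|)})$.

A small circle around $0$ contributes nothing in the limit, by Proposition 4.2(i). The two banks contribute $\int_0^Ne^{-\sigma t}\rho\,d\sigma$. Indenting around a pole on a bank gives the finite part plus half the residue. This proves (1.2).

By Theorem 2, for fixed $(t,x,y)$ and large $n$ the residue at $p_n$ has modulus

$$\asymp n^{-1}e^{-n(t-|x|-|y|)/2}.\tag{5.1}$$

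The upper bound is locally uniform. The lower bound holds also when $x=0$ or $y=0$, because $|a_n|\ne1$.

The density $\rho$ is bounded near $\sigma=0$, and it is $O(\sigma^{-1}e^{\sigma(|x|+|y|)})$ at infinity. The residues of $G$ at $p_n$, and $\rho$, solve (2.1) in each variable. So on compact sets each derivative costs only a factor $C(1+|p|)$. This proves the convergence claims. Formula (1.3) follows from $\psi=\int(\partial_t\mathcal G\,\psi_0+\mathcal G\,\psi_1)\,dy$.

(b) This follows from (5.1).

(c) Let $\chi(t)$ be smooth, equal to $0$ for $t\le-1$ and to $1$ for $t\ge0$. Then $F=(\partial_t^2+H)(\chi\psi)$ is smooth and supported in $[-1,0]\times[-L-1,L+1]$. Its Laplace transform is entire and decays rapidly in vertical strips. It equals

$$\hat F(p)=p\psi_0+\psi_1+(H+p^2)\int_{-1}^0e^{-pt}\chi\psi\,dt.\tag{5.2}$$

For $t\ge0$,

$$\psi=\frac1{2\pi i}\int_{\operatorname{Re}p=a}e^{pt}G(p)\hat F(p)\,dp.\tag{5.3}$$

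Dominated convergence and (5.2) give

$$\lim_{x\to\infty}\psi(\tau+x,x)=\frac1{2\pi i}\int_{\operatorname{Re}p=a}e^{p\tau}\int\frac{f_-(y,p)}{W(p)}(p\psi_0+\psi_1)\,dy\,dp.$$

Use $p^2f_-=-Hf_-$ and integrate by parts. By (3.4), the inner integral is then $O(|p|^{-2}e^{|\sigma|L})$ outside the discs. Near $0$ it is $O(|p|^{-1/2})$, by Proposition 4.2(i). The argument of (a) now applies for $\tau>L$. ∎

**Proof of Theorem 5.** The order of a pole of $G$ is at most the order of vanishing of $D$. Take $\delta$ from Proposition 4.2(ii), and let $T\ge\max(1,\delta\ell)$.

By Lemma 2.1, $\log|D|\le CT$ on $\{T/2<|p|<4T,\ |\arg p|<2\pi\}$, uniformly in $\ell$. The interval $[T,2T]$ contains a point with $q^2=-1$, and there $D=2W\ge1$. Rescale by $T$, map the region conformally to a disc, and apply Jensen's formula. It follows that $D$ has at most $CT$ zeros in $\Sigma\cap\{T\le|p|\le2T\}$.

Sum over dyadic $T$, and use Proposition 4.2 for the remaining region. Each $\ell$ contributes at most $CR$ poles with $|p|\le R$. It contributes none if $\ell\ge\max(\ell_0,R/\delta)$. Summing with weights $2\ell+1$ gives $CR^3$. ∎

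## 6. Proof of Theorem 3

We use the following consequence of Carleman's formula [GO, Ch. 1]. Let $\Phi\not\equiv0$ be meromorphic near $\{\operatorname{Re}p\le0\}$. Suppose it is polynomially bounded on the imaginary axis, and that $|\Phi|\le e^{CR}$ on a sequence of left semicircles $|p|=R\to\infty$. Then along that sequence

$$\sum_{1<|p|<R,\ \operatorname{Re}p<0}\operatorname{ord}_p(\Phi)\,|\operatorname{Re}p|\,\big(|p|^{-2}-R^{-2}\big)\le C',\tag{6.1}$$

where poles have negative order. A sequence of simple zeros $-n/2+O(1)$ contributes $2\log R+O(1)$ to this sum.

**Claim.** *Let $T_0,T_1$ be compactly supported distributions on $\mathbb R$. If*

$$\Phi(p)=\langle T_0+pT_1,\ f_-(\cdot,p)\rangle$$

*vanishes at $p_n$ and $\bar p_n$ for all $n\ge n_1$, then $T_0=T_1=0$.*

*Proof.* By Proposition 3.1, conjugation symmetry and (2.1),

$$|\Phi(p)|\le C|p|^Ce^{C|\operatorname{Re}p|}$$

for $\operatorname{Re}p\le0$, $|p|\ge1$ and $\operatorname{dist}(2p,\mathbb Z)\ge\frac14$. The function $\Phi$ has two sequences of zeros and at most one sequence of simple poles. If $\Phi\not\equiv0$, the sum in (6.1) would be at least $(4-2)\log R-O(1)$. Hence $\Phi\equiv0$.

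By the recurrence for $h_j$, the residue of $f_-(\cdot,p)$ at $p=-n/2$ is a solution that is $O(e^{nx/2})$ as $x\to-\infty$. So it is a multiple of $f_-(\cdot,n/2)$. For large $n$ the multiple is nonzero, because the second amplitude of $\phi(\cdot,-n/2)$ is $\pm\kappa+O(\varepsilon)$.

Taking residues in $\Phi\equiv0$, we find that

$$\tilde\Phi(p)=\langle T_0+pT_1,\ f_-(\cdot,-p)\rangle$$

vanishes at $-n/2$ for all large $n$. This function has no poles in $\operatorname{Re}p\le0$, and by (2.7) it obeys the same growth bound as $\Phi$. So (6.1) forces $\tilde\Phi\equiv0$.

For $2p\notin\mathbb Z$, the functions $f_-(\cdot,\pm p)$ span the solutions of (2.1). So $T_0+pT_1$ annihilates all these solutions. Replacing $p$ by $-p$, so does $T_0-pT_1$. Hence each $T\in\{T_0,T_1\}$ annihilates them.

For $\operatorname{Re}p>0$ it follows that $(H+p^2)^{-1}T$ has compact support. It therefore equals the solution of $(H+p^2)u=T$ that vanishes near $-\infty$, which is entire in $p^2$.

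Now let $\varphi$ be a test function, and let $E_\lambda$ be the spectral resolution of $H$. The complex measure $d\langle E_\lambda T,\varphi\rangle$ is finite, since $T$ lies in some negative Sobolev space and $\varphi$ lies in the domain of every power of $H$. We have just shown that its Stieltjes transform extends to an entire function. So the measure vanishes, and $\langle T,\varphi\rangle=0$. ∎

By the Claim and the Hahn–Banach theorem, the Cauchy data $(u_n,p_nu_n)$ and their conjugates, for $n\ge n_1$, span a dense subspace of $C^\infty(\mathbb R)^2$. By finite speed of propagation, the solution map is continuous from this space to $C^\infty(\mathbb R^2)$. This proves the first assertion.

The coefficient of $e^{p_nt}u_n$ in (1.3) is a nonzero multiple of $\int u_n(p_n\psi_0+\psi_1)\,dy$, and similarly for the conjugate mode. So the second assertion is the Claim with $(T_0,T_1)=(\psi_1,\psi_0)$. ∎

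## 7. Large angular momentum and the proof of Theorem 4

**Proposition 7.1.** *Let $b,\delta,\nu>0$, with $\nu\notin\frac2{\sqrt{27}}(\mathbb N_0+\frac12)$. There are $C,K,\ell_1$ such that for $\ell\ge\ell_1$ and $p=-\nu+ik$ with $k\ge\delta\ell/2$, we have $W\neq0$ and*

$$|G(x,y;p)|\le Ck^K\qquad(|x|,|y|\le b).$$

*Proof.* For large $\ell$, the explicit formula for $V$ shows that it has a single real critical point $x_\ell$. This is a maximum, with value $V_*$, and

$$r(x_\ell)\to\tfrac32,\qquad\frac{V_*}{\ell^2}\to\frac4{27},\qquad-\frac{V''(x_\ell)}{2V_*}\to\Omega^2,\qquad\text{where }\Omega=\frac2{\sqrt{27}}.$$

On compact sets, $|V'|\asymp\ell^2|x-x_\ell|$. By Section 2, $V$ is holomorphic in a region $|\operatorname{Im}x|\le\theta_0(1+|\operatorname{Re}x|)$, and there $|V''|\le C\ell^2(1+|x|)^{-2}$.

*Step 1: a coercive contour.* Let $J=\{V\ge k^2\}\cup\{x_\ell\}$. This is an interval or a point, and it lies in a fixed compact set. For $\xi\in\mathbb R$ let $\xi^*$ be the nearest point of $J$, and put $d=\xi-\xi^*$. Outside $J$,

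$$d\cdot V'\le0,\qquad k^2-V\ge ck^2\min(d^2,1).\tag{7.1}$$

The second inequality is trivial if $k^2\ge2V_*$. Otherwise $k\asymp\ell$, and it follows by integrating $V'$ from $\xi^*$.

For a small fixed $\theta>0$, put $\gamma(\xi)=\xi-i\theta d(\xi)$. On $H^1(\mathbb R)$ define

$$\mathfrak a(u,v)=\int\Big(\frac{u'\bar v'}{\gamma'}+\gamma'\,(V\circ\gamma+p^2)\,u\bar v\Big)d\xi,\qquad\|u\|_k^2=\|u'\|^2+k\|u\|^2.$$

Let $\mathcal I(z)=\operatorname{Im}\big((1+i\theta/2)z\big)$. Then $\mathcal I(1/\gamma')\ge\theta/2$ everywhere. On $J$,

$$\mathcal I\big(\gamma'(V\circ\gamma-k^2)\big)=\tfrac\theta2(V-k^2).$$

Outside $J$, Taylor's formula shows that the same quantity equals

$$\tfrac\theta2(k^2-V)-\theta\big(1+\tfrac{\theta^2}2\big)\,d\cdot V'+O\big(\theta^2\ell^2\min(d^2,1)\big).$$

By (7.1), this is at least $\frac\theta4(k^2-V)$ if $\theta$ is small. Since $|p^2+k^2|\le Ck$, we obtain

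$$\|u'\|^2+\int|V-k^2||u|^2\le C|\mathfrak a(u,u)|+Ck\|u\|^2.\tag{7.2}$$

*Step 2: an a priori estimate.* We claim that for large $\ell$,

$$\|u\|_k\le C\sup_{\|v\|_k=1}|\mathfrak a(u,v)|.\tag{7.3}$$

Suppose not. Then there is a sequence $(\ell,k,u)$ with $\ell\to\infty$, $\|u\|_k=1$, and the supremum tending to $0$. By (7.2), $k\|u\|^2\ge c$ and $\int|V-k^2||u|^2\le C$. So for a large fixed $C_1$, the set $S=\{|V-k^2|\le C_1k\}$ satisfies

$$k\int_S|u|^2\ge c/2.\tag{7.4}$$

Since $\|u\|_\infty^2\le\|u\|\|u'\|\le k^{-1/2}$, this gives $|S|\ge\frac c2k^{-1/2}$.

Pass to a subsequence along which $E=(V_*-k^2)/k$ has a limit in $[-\infty,\infty]$.

- If $E\to-\infty$, then $S$ is eventually empty.
- If $E\to+\infty$, then $k\asymp\ell$ and $S$ lies in a fixed compact set. On $S$ we have $|V'|\ge c\ell(V_*-V)^{1/2}\ge ck^{3/2}(E-C_1)^{1/2}$. So $|S|=o(k^{-1/2})$.

Both cases are impossible. Hence $E\to E_0\in\mathbb R$, and both $S$ and $J$ lie within $O(k^{-1/2})$ of $x_\ell$.

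The functions $\eta\mapsto k^{1/4}u(x_\ell+k^{-1/2}\eta)$ have $H^1$ norm one. A subsequence converges weakly, and locally uniformly, to some $U\in H^1$. By (7.4), $U\ne0$. The rescaled contours converge to a real segment, possibly a point, continued by two rays in the directions $\pm(1-i\theta)$.

Passing to the limit in the weak equation, we find that $U$ is the restriction to this contour of an entire solution of

$$-U_{zz}+(E_0-2i\nu-\Omega^2z^2)U=0.$$

In the variable $Z=\sqrt{i\Omega}\,z$ this reads

$$i\Omega(-U_{ZZ}+Z^2U)=(2i\nu-E_0)U.$$

The two rays eventually lie in the sectors $|\arg(\pm Z)|<\pi/4$, and $U$ is square integrable on them. So $U$ is recessive in both sectors, and is therefore a Hermite function. Thus $2i\nu-E_0=i\Omega(2n+1)$ for some $n\in\mathbb N_0$. This contradicts the hypothesis on $\nu$, and (7.3) follows.

*Step 3: the kernel on the contour.* For large $\ell$ we have $\operatorname{Re}\big(p(1-i\theta)\big)=\theta k-\nu>0$. So $f_\pm\circ\gamma$ decays exponentially at $\pm\infty$. If $W=0$, then $f_+\circ\gamma$ would violate (7.3). Hence $W\ne0$.

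For fixed $\eta$, the function

$$u(\xi)=W^{-1}f_-\big(\gamma(\min(\xi,\eta))\big)\,f_+\big(\gamma(\max(\xi,\eta))\big)$$

satisfies $\mathfrak a(u,v)=\overline{v(\eta)}$. By (7.3) and the Sobolev inequality,

$$|f_-(\gamma(\xi))f_+(\gamma(\eta))|\le C|W|\qquad(\xi\le\eta).$$

Write $[f]=|f|+|f'|$. Along $\gamma$, solutions satisfy $|f''|\le Ck^2|f|$. By Taylor's formula, $[f](\gamma(\xi))$ is at most $Ck$ times the supremum of $|f\circ\gamma|$ on either adjacent interval of length $1/k$. Use the left interval for $f_-$ and the right interval for $f_+$. This gives

$$[f_-](\xi)\,[f_+](\eta)\le Ck^2|W|\qquad(\xi\le\eta,\ \ \xi,\eta\in J).\tag{7.5}$$

*Step 4: return to the real axis.* Let $|x|\le b$ with $x\notin J$. Between $x^*$ and $x$, the function $\Theta=k^2-V+k$ is monotone. By (7.1), $c(k^2d^2+k)\le\Theta\le2k^2$.

A solution of (2.1) satisfies $f''=(-\Theta+O(k))f$. So $\mathcal E=|f'|^2+\Theta|f|^2$ obeys

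$$|\mathcal E'|\le\big(|\Theta'|/\Theta+Ck\,\Theta^{-1/2}\big)\mathcal E.$$

The integral of the bracket is $O(\log k)$. Hence $[f](x)\le Ck^C[f](x^*)$. Since $x\le y$ implies $x^*\le y^*$, the proposition follows from (7.5). ∎

**Proof of Theorem 4.** Define $F$ as in Section 5, now for the full equation, and put $b=L+1$. By finite-time energy estimates, for every $j$ there is $K$ such that

$$\|\hat F_\ell(p)\|_{H^j}\le C(1+\ell+|p|)^{-j}\|(\psi_0,\psi_1)\|_{H^K},\qquad-\nu\le\operatorname{Re}p\le a.\tag{7.6}$$

For each $\ell$, move the contour in (5.3) to $\operatorname{Re}p=-\nu$, wrapping it around the cut. This is justified by (3.4) and Proposition 4.2(i). Only finitely many poles are crossed, by Theorem 2.

By (5.2), $G_\ell\hat F_\ell$ and $G_\ell(p\psi_{0,\ell}+\psi_{1,\ell})$ differ by an entire function. So the residues and the cut integral are those in the theorem, and the remainder is

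$$\psi_{{\rm rem},\ell}=\frac1{2\pi i}\int_{\operatorname{Re}p=-\nu}e^{pt}G_\ell(p)\hat F_\ell(p)\,dp.$$

On this line, the norm of $G_\ell(p)$ on $L^2(-b,b)$ is at most $C(1+\ell+|p|)^C$, uniformly in $\ell$. Indeed:

- for large $\ell$ and $|p|\le\delta\ell$, use Proposition 4.2(ii);
- for large $\ell$ and all other $p$ on the line, use Proposition 7.1 and conjugation;
- for the finitely many remaining $\ell$, use (3.4) and the absence of poles on the line.

Derivatives in $x$ and on $S^2$ cost only powers of $1+\ell+|p|$, by the equation. So (7.6) and Sobolev embedding show that $\sum_\ell\psi_{{\rm rem},\ell}$ converges in $C^\infty$ and satisfies the stated bound.

For large $\ell$, Proposition 4.2(ii) bounds $\rho_\ell$ uniformly on $(0,\nu]$. So the sum of the cut integrals converges in $C^\infty$. So does $\sum_\ell\psi_\ell$, and therefore so does the sum of the residue terms. ∎
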